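\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H^3}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}\quad}

\begin{document}

\title{Cubulations of bounded dimension\\ for hyperbolic $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that every closed hyperbolic $3$--manifold contains a filling immersed incompressible surface with the $k$--plane property, where $k$ depends only on a lower bound for the injectivity radius. The manifold is homotopy equivalent to a cube complex of non-positive curvature whose dimension and vertex degrees are bounded in the same way. Hence there is a universal constant $d$ such that every closed hyperbolic $3$--manifold group has a subgroup of finite index acting freely and cocompactly on a CAT$(0)$ cube complex of dimension at most $d$.
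\end{abstract}

\section{Introduction}

A cubing of non-positive curvature on a $3$--manifold is dual to an immersed incompressible surface which fills the manifold and has the $4$--plane property of Hass and Scott \cite{HS}: no four of its lifts to the universal cover meet in pairs. Aitchison and Rubinstein \cite{AR1}, \cite{AR2} built a combinatorial theory on such surfaces and asked how large a class of manifolds it reaches. Li \cite{Li} showed that many closed hyperbolic $3$--manifolds have no cubing. On the other hand, Bergeron and Wise \cite{BW} deduced from the surfaces of Kahn and Markovic \cite{KM1} that every closed hyperbolic $3$--manifold is homotopy equivalent to a compact cube complex of non-positive curvature. This is the input to Agol's proof of the virtual Haken conjecture \cite{Ag}.

What is lost in this generality is the number $4$. The surfaces have the $k$--plane property for some $k$ (cf \cite{RS}) and the cube complex has some finite dimension, but the construction gives no control of either number. Lifting to a finite cover does not help, since the pattern of planes in the universal cover stays the same.

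The aim of this paper is to bound these numbers uniformly. For each $r>0$ we find $k$ such that every closed hyperbolic $3$--manifold $M$ with no closed geodesic shorter than $r$ contains a strongly filling quasi-Fuchsian surface with the $k$--plane property (Theorem \ref{T:plane}). Moreover $M$ is homotopy equivalent to a cube complex of non-positive curvature whose dimension and vertex degrees are bounded in terms of $r$ alone (Theorem \ref{T:cube}). It follows that there is a single constant $d$ such that \emph{every} closed hyperbolic $3$--manifold has a finite cover homotopy equivalent to such a complex of dimension at most $d$ (Corollary \ref{C:virtual}). As far as we know, no bound independent of the manifold was previously available, even after passing to finite covers. Our constants are very large. We do not obtain $k=4$, and we do not decide whether some finite cover has a cubing.

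The main step is to construct a nearly geodesic surface which passes close to every tangent plane of $M$, but has bounded area in every unit ball (Theorem \ref{T:surface}). We first choose closed framed curves, spread evenly through $M$ with bounded density. Right-angled hexagons are attached to these curves along alternate sides, with fractional weights. The weights must satisfy matching equations, as in normal surface theory. We solve these by local formulae, so that the denominators are bounded independently of $M$. Gluing the hexagons creates no interior vertices and hence no branch points. After a covering of bounded degree, the resulting surface can be joined to a second one on the other side of the curves. Neither mixing nor the theorem of Kahn and Markovic is used.

Several of the ideas have earlier sources. Approximate actions on the frame bundle, and the use of Haar measure to solve their weight equations, are due to Bowen \cite{Bo1}, \cite{Bo2}, who treated free groups. Joining pieces with opposite framings, and correcting a nearly balanced measure homologically, are central to \cite{KM1} and \cite{KM2}. Matching equations for graphs carrying prescribed curves appear in \cite{Wo}, and averaging over local corrections is familiar from fractional decompositions of graphs \cite{BKLMO}. The covering argument in Section \ref{S:Closed} is that of Neumann \cite{Ne}, and the cube complex is Sageev's \cite{Sa}. See \cite{Ha} for recent work on the filling properties of nearly geodesic surfaces in a fixed manifold.

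\section{Preliminaries}\label{S:Prelim}

In this section we fix terminology and choose the curves along which the surface will be built. All $3$--manifolds are closed, connected and hyperbolic, and we write $M=\Gamma\backslash\HH$. Surfaces need not be connected.

\begin{defn}
$M$ is \emph{$r$--thick} if each of its closed geodesics has length at least $r$.
\end{defn}

\begin{defn}
Let $S$ be a closed immersed surface in $M$ whose lifts to $\HH$ are properly embedded planes. It has the \emph{$k$--plane property} if among any $k$ lifts there are two which are disjoint. It is \emph{strongly filling} \cite{RS} if any two points at infinity are separated by the limit set of some lift.
\end{defn}

\begin{nota}
Let $G$ be the group of orientation preserving isometries of $\HH$. Fix a geodesic plane $\Pi$ and a quadrilateral $K\subset\Pi$ with sides $a,t,b,j$ in cyclic order, having angle $\pi/3$ between $t$ and $b$ and right angles elsewhere. The same letters denote the half-turns of $\HH$ about these sides. They act on $\Pi$ as reflections, with fundamental domain $K$, and generate
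\[
\Delta=\langle a,t,b,j\mid a^2,\ t^2,\ b^2,\ j^2,\ (at)^2,\ (bt)^3,\ (bj)^2,\ (ja)^2\rangle\subset G .
\]
Put $y=bt$ and $A=\langle a,t,b\rangle$. The group $A$ is presented by the relations not involving $j$.

We identify $g\in A$ with the \emph{tile} $gK$. The tiles fill a convex region $\Pi_A$, whose boundary geodesics we call \emph{lines}. The tiles $g,gb,gy,gyb,gy^2,gy^2b$, in this cyclic order, form a right-angled \emph{hexagon}. Three of its sides lie on lines and the other three are \emph{seams}. The graph dual to the seams is a trivalent tree. Let $\ell(g)$ be the line containing the side $j$ of the tile $g$. Let $e(g)$ be the seam containing its side $a$, directed from $\ell(g)$ to $\ell(gt)$. The tiles along $\ell(g)$ form the coset $g\langle a,b\rangle$. Also $e(ga)=e(g)$, and $e(gt)$ is the reverse of $e(g)$.

Give $G$ a left invariant Riemannian metric $d$ which is also right invariant under the finite group $\langle b,t\rangle$. Right multiplication by any element of $G$ is Lipschitz and preserves volume.
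\end{nota}

Until Theorem \ref{T:surface} we assume that $M$ is orientable. So $\Gamma\subset G$, and $G$ acts on the right of the frame bundle $Y=\Gamma\backslash G$, to which $d$ descends.

If $M$ is $r$--thick, there is $r_0=r_0(r)>0$ such that, for every $z\in Y$, the map $g\mapsto zg$ is injective on each $r_0$--ball of $G$, on the $r_0$--neighbourhood of $\langle a,t\rangle$, and on that of $\langle b,t\rangle$. For if $zg=zg'$ with $g,g'$ in one of the last two sets, then $g'g^{-1}$ lies in a conjugate of $\Gamma$ and moves a corner of $K$ by less than $r$. The case of a ball follows by translation. When $z'$ is close to $zt$ or to $zy$, we write $z^{-1}z'$ for the unique $g$ near $t$ or $y$ with $z'=zg$.

\begin{defn}
Let $\Lambda\subset\Delta$ be generated by some of $a,t,b,j$. An \emph{$\epsilon$--action} of $\Lambda$ is a finite right $\Lambda$--set $\Omega$ with a \emph{position} map $\phi\colon\Omega\to Y$, such that $d(\phi(\omega)s,\phi(\omega s))<\epsilon$ for all $\omega\in\Omega$ and each of these generators $s$.
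\end{defn}

\begin{defn}
A \emph{$\delta$--net} is a $\delta$--action $(P,\phi)$ of $\langle a,b\rangle$, in which $a$ and $b$ have no fixed points, together with a partition of $Y$ into Borel sets $Y_p\subset B(\phi(p),\delta)$, $p\in P$, all of the same volume $\theta$.
\end{defn}

\begin{rems}
\begin{enumerate}
\item The orbits of the infinite dihedral group $\langle a,b\rangle$ on $P$ are the closed framed curves mentioned in the introduction.
\item Let $V_R$ be the volume of an $R$--ball in $G$. An $R$--ball in $Y$ contains the positions of at most $V_{R+\delta}/\theta$ elements of $P$. If $2\delta\le R\le r_0$, it contains the positions of at least $V_{R/2}/\theta$ elements.
\item Since $j$ commutes with $a$ and $b$, replacing $\phi(p)$ by $\phi(p)j$ turns a $\delta$--net into an $L\delta$--net with the same $\theta$. Here $L\ge1$ is a Lipschitz constant for $j$.
\end{enumerate}
\end{rems}

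\begin{lem}\label{L:net}
Given $r$ and $\delta$ there is $\theta_0>0$ such that every $r$--thick $M$ has a $\delta$--net with $\theta\ge\theta_0$.
\end{lem}

\begin{proof}
Let $s$ be $a$ or $b$. Averaging over $s$ gives a uniformly equivalent metric on $Y$ for which $s$ is an isometry. The quotient $Y/s$ is a closed connected manifold with injectivity radius bounded below in terms of $r$. Let $\sigma$ be small compared with $\delta$ and $r_0$, and take the Voronoi cells of a maximal $\sigma$--separated subset of $Y/s$. Their Haar volumes have a lower bound $v=v(\sigma)$, valid for both choices of $s$. Choose an integer $n$ so that $\theta=\vol(Y)/2n$ lies in $[v/2,v]$.

Join two cells if their closures meet, choose a rooted spanning tree, and work from the leaves to the root. Each cell, together with the remainders received from its children, is cut into Borel pieces of volume $\theta$ and a remainder of volume less than $\theta$. The remainder is taken inside the cell itself and is passed to the parent. At the root the remainder has volume zero and is added to one of the pieces. Every piece has diameter at most $6\sigma$. Lifting, we obtain a partition $\mathcal Y_s$ of $Y$ into $2n$ sets of volume $\theta$ and diameter less than $\delta$, which are freely permuted by $s$.

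Any $m$ sets of $\mathcal Y_a$ meet at least $m$ sets of $\mathcal Y_b$, by volume. So Hall's marriage theorem matches each set of $\mathcal Y_a$ with a set of $\mathcal Y_b$ meeting it. Let $P$ be the set of matched pairs, with $a$ acting through the first member and $b$ through the second. Let $\phi(p)$ be a point common to the two members of $p$, and let $Y_p$ be the second member. Then $\phi(p)s$ and $\phi(ps)$ lie in the same set of $\mathcal Y_s$, as required.
\end{proof}

\section{Local models}\label{S:Local}

This section contains four facts about $G$ which do not involve $M$. The first will provide an approximate solution of the matching equations, and the other three will be used to correct it.

\begin{lem}\label{L:density}
For every $\lambda>0$ there is a continuous probability density $W(h_1,h_2)$ on $G\times G$, with $W(y,y)>0$, which has the following properties. Put $h_3=(h_1h_2)^{-1}$.
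\begin{enumerate}
\item On the support of $W$, each $h_i$ is within $\lambda$ of $y$.
\item If $(h_1,h_2)$ is distributed according to $W$, then the six elements $(bh_i)^{\pm1}$ all have the same continuous density $F$, and $F(aga)=F(g)$ for all $g$.
\end{enumerate}
\end{lem}

\begin{proof}
Glue six hexagons along their seams, in the pattern of the graph $K_{3,3}$, to form an orientable surface $Q_0$. Since $K_{3,3}$ is not planar, $Q_0$ has positive genus. We have $Q_0=A_0\backslash\Pi_A$ for a torsion-free subgroup $A_0\subset A$ of index $36$.

Let $\mathcal V$ be the set of functions $u$ from the directed seams of $\Pi_A$ to $G$ satisfying three conditions:
\begin{itemize}
\item[-] reversing $e$ inverts $u_e$;
\item[-] $u_{\gamma e}=\gamma u_e\gamma^{-1}$ for $\gamma\in A_0$;
\item[-] $u_{e_1}u_{e_2}u_{e_3}=1$ when $e_1,e_2,e_3$ are the seams traversed in going once around a hexagon.
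\end{itemize}
Thus $\mathcal V$ is defined in $G^9$ by one $G$--valued equation for each hexagon of $Q_0$. Linearised at $u\equiv1$, the equation says that the three vectors in the Lie algebra $\mathfrak g$ assigned to the seams of the hexagon sum to zero.

Fix a hexagon $H$ of $Q_0$. We claim that the linearised equations at the other five hexagons can be solved with arbitrary right hand sides, using only the six seams not on $H$. Otherwise there is a non-zero $A_0$--equivariant assignment of covectors in $\mathfrak g^*$ to the hexagons of $\Pi_A$ not lying over $H$, which gives equal values to adjacent hexagons. It is constant on each component of the preimage of $Q_0-H$. The surface $Q_0-H$ has spine $K_{2,3}$, so the stabiliser of such a component is a discrete free group of rank two. By the Killing form, this group fixes a non-zero vector of $\mathfrak g$. But two hyperbolic elements with different axes fix no common non-zero vector. This proves the claim.

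It follows that all six equations have surjective linearisation, so $\mathcal V$ is a manifold near $u\equiv1$. It also follows that restriction to the seams of any one hexagon is a submersion, near this point, to the manifold of triples with product $1$.

For $u\in\mathcal V$ and $g\in A$ put
\[
\tau(g)=g^{-1}u_{e(g)}\,gt,\qquad h_i(g)=b\,\tau(gy^{i-1}b)\quad(i=1,2,3).
\]
These depend only on the coset $A_0g$. Since $a$ and $t$ commute,
\begin{equation}\label{E:tau}
\tau(gt)=\tau(g)^{-1},\qquad \tau(ga)=a\,\tau(g)\,a .
\end{equation}
Also $h_1(g)h_2(g)h_3(g)=g^{-1}u_{e(gb)}u_{e(gyb)}u_{e(gy^2b)}\,g=1$. For each $g$, the map $u\mapsto(h_1(g),h_2(g))$ is a submersion near $u\equiv1$, where its value is $(y,y)$.

Choose $u$ at random, according to a smooth density on $\mathcal V$ which is positive at $u\equiv1$ and supported very near it. Choose the coset $A_0g$ independently and uniformly. Then $(h_1(g),h_2(g))$ has a smooth density $W$, which is positive at $(y,y)$ and satisfies (1). Right multiplication permutes the cosets, so each $bh_i(g)$ has the same law as $\tau(g)$. By \eqref{E:tau} this law is invariant under inversion and under conjugation by $a$.
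\end{proof}

The next lemma says that an error at one seam can be passed to finitely many distant seams, where it becomes as small as we please.

\begin{lem}\label{L:tree}
For every $\epsilon>0$ there is $\lambda>0$ with the following property. For every $\kappa>0$ there is a finite connected union of hexagons $\Sigma\subset\Pi_A$, containing $K$ and having $e(1)$ in its frontier, such that whenever $d(\tau,t)<\lambda$ there are elements $v_\ell\in B(1,1)$, one for each line meeting $\Sigma$, for which $\psi(g)=v_{\ell(g)}\,g$ satisfies:
\begin{enumerate}
\item $\psi(1)=1$ and $\psi(t)=\tau$;
\item $d(\psi(g)t,\psi(gt))<\epsilon$ for every tile $g$ of $\Sigma$;
\item $d(\psi(g)t,\psi(gt))<\kappa$ if the seam of $g$ is in the frontier of $\Sigma$ and is not the seam of $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Take three distinct rays in the dual tree which start by crossing $e(1)$ into the hexagon containing $K$. Number them in order from $\ell(1)$ to $\ell(t)$. As $A$ acts cocompactly on the convex set $\Pi_A$, the rays are quasi-geodesics with distinct endpoints $\zeta_1,\zeta_2,\zeta_3$ at infinity. Let $N_i\cong\mathbb C$ be the group of parabolic elements fixing $\zeta_i$. The Lie algebras of the $N_i$ span $\mathfrak g$. So for small $\lambda$ we can write $\tau t=n_1n_2n_3$, where $n_i\in N_i$ is within $O(\lambda)$ of $1$.

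For a line $\ell$ on the relevant side of $e(1)$, put $v_\ell=n_1\cdots n_i$, where $i$ is the number of rays separating $\ell$ from $\ell(1)$. Then (1) holds. Up to inversion, $v_{\ell(g)}^{-1}v_{\ell(gt)}$ is the product of those $n_i$ whose rays cross $e(g)$. Hence $d(\psi(g)t,\psi(gt))$ is at most the sum of $d(1,g^{-1}n_ig)$ over these $i$.

Put $\zeta_i$ at infinity in the upper half space model, so that $n_i$ is a translation of length $O(\lambda)$. If the tile $g$ is at Euclidean height $h$, then $d(1,g^{-1}n_ig)=O(\lambda/h)$. Along the $i$th ray, $h$ is bounded below and tends to infinity. So (2) holds if $\lambda$ is small, for any $\Sigma$. Condition (3) holds if $\Sigma$ is the union of the hexagons along long enough initial segments of the three rays.
\end{proof}

The last two lemmas depend on the fact that the half-turns lie in the connected group $G$.

\begin{lem}\label{L:odd}
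For every $\kappa>0$ there is a sequence $1=g_0,g_1,\dots,g_n=1$ in $G$, with $n$ odd and $d(g_it,g_{i+1})<\kappa$ for all $i$.
\end{lem}

\begin{proof}
Two steps lead from $g$, through $gt$, to any point within $\kappa$ of $g$. Since $G$ is connected, an even number of steps leads from $1$ to $t$. One more step returns to $1$.
\end{proof}

Consider rational chains of directed edges $[g,h]$ with $g,h\in G$. A \emph{$\kappa$--triangle} is a triple $(g_1,g_2,g_3)$ with $d(g_iy,g_{i+1})<\kappa$, indices being taken modulo $3$. Its boundary is $[g_1,g_2]+[g_2,g_3]+[g_3,g_1]$.

\begin{lem}\label{L:chain}
For every small $\kappa>0$ there are a finite rational chain $\Phi$ of edges and a finite rational combination $\Xi$ of $\kappa$--triangles, such that the boundary of $\Xi$ is
\begin{equation}\label{E:cycle}
[1,y]+[yb,b]+\Phi-y\Phi .
\end{equation}
Moreover the set $U$ consisting of $1$, $b$ and the vertices of $\Phi$ is disjoint from $yU$.
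\end{lem}

\begin{proof}
Write $\sim$ for equality modulo rational boundaries of $\kappa$--triangles. Say that two points are \emph{near} if they are less than $\kappa/4$ apart, and that $[g,h]$ is \emph{good} if $h$ is near $gy$. We show that every cycle of good edges is $\sim0$.

Let $B$ be a ball of radius $\kappa/2$. Every triple in $B\times By\times By^2$ is a $\kappa$--triangle. These triangles form the join of three sets, which is simply connected. So any cycle whose edges run from $By^i$ to $By^{i+1}$, $i=0,1,2$, is $\sim0$. For $g$ near $h$ put $v(g,h)=[g,gy]-[h,gy]$, which is a chain from $g$ to $h$. We obtain
\begin{align}
v(g,h)+v(h,k)&\sim v(g,k) &&\text{for $g,h,k$ mutually near,}\label{E:r1}\\
[g,gy]+v(gy,hy)&\sim v(g,h)+[h,hy] &&\text{for $g$ near $h$,}\label{E:r2}\\
[g,h]&\sim[g,gy]+v(gy,h) &&\text{for $[g,h]$ good.}\label{E:r3}
\end{align}
Let $V(g,h)$ be the sum of the chains $v$ along a finely subdivided path from $g$ to $h$. By \eqref{E:r1} its class depends only on the homotopy class of the path. As $\pi_1(G)$ is finite and the coefficients are rational, the class depends only on $g$ and $h$.

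By \eqref{E:r2}, the class of the cycle $[g,gy]-V(g,gy)$ is locally constant in $g$, and so is constant. Summing over $g=1,y,y^2$ shows that three times this class is the class of the boundary of $(1,y,y^2)$. So it is zero. Now \eqref{E:r3} gives $[g,h]\sim V(g,h)\sim V(1,h)-V(1,g)$ for every good edge, and so every cycle of good edges is $\sim0$.

Take $\Phi=V(b,1)$. Perturb its vertices other than $1$ and $b$, keeping the edges good, so that $U\cap yU=\emptyset$. This is possible because $y$ and $yb$ differ from $1$ and $b$. Since $yby=b$, the chain \eqref{E:cycle} is a cycle of good edges, and $\Xi$ exists.
\end{proof}

\section{The matching equations}\label{S:Match}

We now attach weighted hexagons to a net. The point is that the weights are rational, with a denominator which does not depend on $M$.

\begin{defn}
Let $(P,\phi)$ be a $\delta$--net. A \emph{$\lambda$--pair} is a pair $(p,q)\in P^2$ with $d(\phi(p)t,\phi(q))<\lambda$. A \emph{$\lambda$--triple} is a triple $(p_1,p_2,p_3)$ with $d(\phi(p_i)y,\phi(p_{i+1}))<\lambda$ for all $i$ modulo $3$. Let $\{p,q\}$ be the sum of the indicator functions of $(p,q)$ and $(q,p)$. A \emph{weight} is a real function $w$ on $P^3$, and its \emph{boundary} is the symmetric function
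\[
\partial w=\sum_{p_1,p_2,p_3}w(p_1,p_2,p_3)\bigl(\{p_1b,p_2\}+\{p_2b,p_3\}+\{p_3b,p_1\}\bigr).
\]
For a symmetric function $m$ on $P^2$, put $m^a(p,q)=m(pa,qa)$ and $\overline m(p)=\sum_qm(p,q)$. We call $m$ \emph{balanced} if $m^a=m$, and we call $\overline m$ its \emph{row sum}.
\end{defn}

\begin{rem}
A triple stands for a hexagon with tiles labelled $p_1,p_1b,p_2,p_2b,p_3,p_3b$, and its boundary records the labels on the three seams. These form $(\lambda+\delta)$--pairs if the triple is a $\lambda$--triple. The row sum of a boundary is $b$--invariant, and the row sum of a balanced function is $a$--invariant.
\end{rem}

\begin{thm}\label{T:match}
Given $r$ and $\epsilon$ there is $\delta_0>0$ such that, for all $\delta<\delta_0$ and $\theta_0>0$, there is an integer $N$ with the following property. Every $\delta$--net with $\theta\ge\theta_0$, in any $r$--thick $M$, carries a weight $w\ge0$ which is supported on $\epsilon$--triples and takes values in $N^{-1}\mathbb Z$, such that $\partial w$ is balanced and has row sum $1$.
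\end{thm}

\begin{proof}
We may assume that $\epsilon$ is small compared with $r_0$. Let $\lambda<\epsilon$ be given by Lemma \ref{L:tree} for $\epsilon/2$, and let $W$ and $F$ be given by Lemma \ref{L:density} for $\lambda/2$. Choose a small $\kappa<\epsilon/2$ so that $W(h_1,h_2)\ge c_0>0$ whenever $h_1$ and $h_2$ are within $2\kappa$ of $y$. A constant $\kappa_1$ is chosen in Step 2, then a constant $\eta$ small enough for Steps 2--4, and finally $\delta_0$.

Below, `bounded' and the letter $C$ refer to constants which depend on the choices preceding $\delta_0$, but not on $M$, $\delta$ or the net. Also $o(1)$ denotes a quantity tending to $0$ with $\delta$, uniformly in $M$ and the net.

\step1 We begin with an estimate. For a function $f$ on $P^l$ put $\|f\|=\theta^{1-l}\max|f|$. For $z\in Y$ let $\mu(z)$ be the uniform probability measure on $\{p:d(\phi(p),z)<\eta\}$. It gives each point mass at most $C\theta$.

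Let $f$ be a function on $P^k$, $k\le2$. Suppose that for each $x$ in its support we are given probability measures $\nu_1(x),\dots,\nu_l(x)$ on $P$, and that their supports and the coordinates of $x$ have positions a bounded distance apart. Suppose that each $\nu_i$ is one of two kinds. It is \emph{diffuse} if it gives each point mass at most $C\theta$. It is \emph{sharp} if it is the point mass at the image of a fixed coordinate of $x$ under a fixed permutation of $P$. If different sharp factors use different coordinates, then
\begin{equation}\label{E:spread}
\Bigl\|\sum_xf(x)\,\nu_1(x)\otimes\dots\otimes\nu_l(x)\Bigr\|\le C\|f\| .
\end{equation}
Indeed, if $i$ factors are sharp, then a given $l$--tuple receives contributions from at most $C\theta^{i-k}$ values of $x$. Each contribution is at most $\theta^{k-1}\|f\|(C\theta)^{l-i}$.

\step2 \emph{There is $\kappa_1>0$ such that every symmetric function $e$, supported on $\kappa_1$--pairs and with $b$--invariant row sum, is the boundary of a weight $w_1$ supported on $2\kappa$--triples, with $\|w_1\|\le C\|e\|$.}

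Take $\Phi$, $\Xi$ and $U$ from Lemma \ref{L:chain}. For $p\in P$ and $v\in U$, let $\nu_p(v)$ be the point mass at $p$ if $v=1$, the point mass at $pb$ if $v=b$, and $\mu(\phi(p)v)$ otherwise. Suppose that $(pb,q)$ is a $\kappa_1$--pair. Assign to each vertex $v$ of $\Xi$ the measure
\[
\nu_p(v)\ \text{ if }v\in U,\qquad \nu_q(y^{-1}v)\ \text{ if }v\in yU,\qquad \mu(\phi(p)v)\ \text{ otherwise.}
\]
Replacing each triangle of $\Xi$ by the product of its three measures gives a weight $\Xi(p,q)$. There are only finitely many vertices $v$. So if $\kappa_1$ is small and $\eta,\delta\le\kappa_1$, the measure assigned to $v$ is supported within $\kappa/2$ of $\phi(p)v$. Then $\Xi(p,q)$ is supported on $2\kappa$--triples.

For probability measures $\nu,\nu'$ put $\langle\nu,\nu'\rangle=\sum\nu(p')\nu'(q')\{p'b,q'\}$. The boundary of $\nu_1\otimes\nu_2\otimes\nu_3$ is $\sum_i\langle\nu_i,\nu_{i+1}\rangle$. Each of the edges $[1,y]$ and $[yb,b]$ in \eqref{E:cycle} therefore contributes $\{pb,q\}$, and
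\[
\partial\,\Xi(p,q)=2\{pb,q\}+\Phi(p)-\Phi(q).
\]
Here $\Phi(p)$ is obtained from $\Phi$ by replacing each edge $[v,v']$ by $\langle\nu_p(v),\nu_p(v')\rangle$, so it depends only on $p$. Put $w_1=\frac14\sum_{p,q}e(pb,q)\,\Xi(p,q)$. Then
\[
\partial w_1=e+\tfrac14\sum_p\bigl(\overline e(pb)-\overline e(p)\bigr)\Phi(p)=e .
\]
The sharp factors come from the vertices $1,y,b,yb$. Two of these can lie in one $\kappa$--triangle only if they are $1,y$ or $b,yb$. In both cases one factor uses $p$ and the other uses $q$. So \eqref{E:spread} gives the bound on $w_1$.

\step3 \emph{Every $a$--invariant function $u$ on $P$ is the row sum of a balanced function $e'$ supported on $\kappa_1$--pairs, with $\|e'\|\le C\|u\|$.}

Apply Lemma \ref{L:odd} with a constant much smaller than $\kappa_1$. Given $p$, let $\nu_0=\nu_n$ be the point mass at $p$, and let $\nu_i=\mu(\phi(p)g_i)$ for $0<i<n$. Since $n$ is odd,
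\[
E(p)=\tfrac12\sum_{i=0}^{n-1}(-1)^i(\nu_i\otimes\nu_{i+1}+\nu_{i+1}\otimes\nu_i)
\]
has row sum equal to the point mass at $p$. Put $E=\sum_pu(p)E(p)$ and $e'=\frac12(E+E^a)$. This is balanced and has row sum $u$. Since $a$ is Lipschitz and commutes with $t$, it is supported on $\kappa_1$--pairs when $\eta$ and $\delta$ are small. The bound follows from \eqref{E:spread}.

\step4 \emph{Let $f\ge0$ be symmetric and supported on $\lambda$--pairs. Then there is a weight $w_2\ge0$, supported on $\epsilon$--triples, with
\[
\partial w_2=f+m+e,\qquad \|e\|\le C\|f\|,\qquad \|\overline{\partial w_2}\|\le C\|f\|,
\]
where $m$ is balanced and $e$ is supported on $\kappa_1$--pairs.}

Take $\Sigma$ from Lemma \ref{L:tree} for the constant $\kappa_1/2$. On each line $\ell$ meeting $\Sigma$ fix a tile $g_\ell$ of $\Sigma$, using the tiles $1$ and $t$ on the lines $\ell(1)$ and $\ell(t)$. Given a $\lambda$--pair $(p,q)$, let $\psi$ be given by the lemma for $\tau=\phi(p)^{-1}\phi(q)$.

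We label the tiles of $\Sigma$ at random by elements of $P$. Put $\pi(1)=p$ and $\pi(t)=q$. On every other line choose $\pi(g_\ell)$ independently, with law $\mu(\phi(p)\psi(g_\ell))$. Extend by $\pi(g_\ell x)=\pi(g_\ell)x$ for $x\in\langle a,b\rangle$. Since $\psi(g_\ell x)=\psi(g_\ell)x$, the position of $\pi(g)$ is as close as we wish to $\phi(p)\psi(g)$, once $\eta$ and $\delta$ are small.

In each hexagon of $\Sigma$ fix a tile $g$ and form the $\epsilon$--triple $(\pi(g),\pi(gy),\pi(gy^2))$. Let $T(p,q)\ge0$ be the expectation of the sum of these triples. In its boundary, the seam of $K$ contributes $\{p,q\}$. An interior seam contributes terms $\{p',q'\}+\{p'a,q'a\}$, which are balanced. The remaining frontier seams contribute $\kappa_1$--pairs.

Put $w_2=\frac12\sum f(p,q)T(p,q)$, and let $m$ and $e$ collect the contributions of the last two kinds. The label of a tile is sharp on $\ell(1)$ and $\ell(t)$, and diffuse on the other lines. The two tiles at the ends of a seam lie on different lines, so their labels are independent. Both bounds now follow from \eqref{E:spread}, with $l=2$ and $l=1$.

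\step5 Now we construct $w$. Fix an integer $N_0\ge1/(\delta\theta_0^2)$. On an $\epsilon$--triple put $h_i=\phi(p_i)^{-1}\phi(p_{i+1})$, so that $h_1h_2h_3=1$. Let $w_0(p_1,p_2,p_3)$ be $\theta^2W(h_1,h_2)/6$, rounded down to a multiple of $1/N_0$. Put $w_0=0$ on all other triples, and let $m_0=\partial w_0$.

The value $m_0(p,q)$ is a sum of six terms, in each of which the third member of the triple ranges over $P$. Since the sets $Y_{p'}$ have volume $\theta$ and diameter at most $2\delta$, these terms are Riemann sums for the densities of the six elements $(bh_i)^{\pm1}$. (Here we use that $G$ is unimodular.) So for every $(r_0/2)$--pair,
\[
m_0(p,q)=\theta\bigl(F(g)+o(1)\bigr),\qquad g=\phi(p)^{-1}\phi(q).
\]
The support of $F$ lies within $\lambda/2$ of $t$ and is invariant under conjugation by $a$. Also $\phi(pa)^{-1}\phi(qa)$ is within $o(1)$ of $aga$. Hence $m_0$ and $m_0^a$ are supported on $\lambda$--pairs, and
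\[
\|m_0^a-m_0\|=o(1),\qquad\|\overline{m_0}-1\|=o(1).
\]

Apply Step 4 to $f=\max(m_0^a-m_0,0)$. The function $m_0+f=\max(m_0,m_0^a)$ is balanced. Therefore
\[
\partial(w_0+w_2)=m_1+e ,
\]
where $m_1$ is balanced, $e$ is supported on $\kappa_1$--pairs, $\|e\|=o(1)$ and $\|\overline{m_1}-1\|=o(1)$. By Step 3 there is a balanced $e'$, supported on $\kappa_1$--pairs, with row sum $1-\overline{m_1}$ and $\|e'\|=o(1)$. The row sum of $e'-e$ is $1-\overline{\partial(w_0+w_2)}$, which is $b$--invariant. So by Step 2 we have $e'-e=\partial w_1$, with $\|w_1\|=o(1)$.

Put $w=w_0+w_1+w_2$. Then $\partial w=m_1+e'$ is balanced and has row sum $1$. The weights $w_0$ and $w_2$ are non-negative, and $w_1$ is supported on $2\kappa$--triples, where $w_0\ge(c_0/6-\delta)\theta^2$. So $w\ge0$ if $\delta_0$ is small.

Finally, the operators in Steps 2--4 are linear. Their coefficients are sums of products, of bounded length, of fixed rational numbers and masses of the measures $\mu(z)$. Each $\mu(z)$ is uniform on at most $C/\theta_0$ points. So all these coefficients have a common denominator independent of $M$ and of the net. Since $w_0$ has denominator $N_0$, the required $N$ exists.
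\end{proof}

\section{Closed surfaces}\label{S:Closed}

In this section the hexagons are assembled into a closed surface. We use the classical fact that every even permutation of a finite set is a commutator of two permutations of that set \cite{Or}.

\begin{thm}\label{T:action}
Given $r$ and $\epsilon$ there is $D$ such that every orientable $r$--thick $M$ has an $\epsilon$--action $(\Omega,\phi)$ of $\Delta$ with the following properties. The set $\phi(\Omega)$ is $\epsilon$--dense in $Y$, at most $D$ elements of $\Omega$ have positions in any unit ball, and all stabilisers are torsion-free.
\end{thm}

\begin{proof}
Assume that $\epsilon$ is small compared with $r_0$. Choose $\delta$ so that $L\delta<\epsilon/2$ and Theorem \ref{T:match} applies, with $\epsilon/2$, to $L\delta$--nets. Let $(P,\phi)$ be given by Lemma \ref{L:net}. The theorem then applies to both $(P,\phi)$ and $(P,\phi j)$, with the same $N=N(r,\epsilon)$.

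\step1 Let $w$ be the weight for $(P,\phi)$. Take $Nw(p_1,p_2,p_3)$ hexagons for each triple, with tiles labelled $p_1,p_1b,p_2,p_2b,p_3,p_3b$. Let $\Omega_1$ be the set of all their tiles and $\pi\colon\Omega_1\to P$ the labelling. The group $\langle b,t\rangle$ acts on $\Omega_1$ by passing to adjacent tiles, and $\pi$ commutes with $b$. The set
\[
\Omega_1(p,q)=\{\omega:\pi(\omega)=p,\ \pi(\omega t)=q\}
\]
has $N\partial w(p,q)$ elements. Hence every fibre of $\pi$ has $N$ elements, and $\Omega_1(p,q)$ has the same size as $\Omega_1(pa,qa)$.

If $\Omega_1(p,q)$ is not empty, then $p,q,pa,qa$ are distinct, by the choice of $r_0$. So the pairs $(p,q)$, $(q,p)$, $(pa,qa)$, $(qa,pa)$ are distinct. For one pair out of each such four, choose a bijection $\Omega_1(p,q)\to\Omega_1(pa,qa)$. These bijections extend uniquely to an involution $a$ of $\Omega_1$ commuting with $t$. Now $(\Omega_1,\phi\pi)$ is an $\epsilon$--action of $A$, and $\pi$ commutes with $a$ and $b$.

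\step2 Take a copy of $K$ for each element $\omega$ of the $A$--set $\Omega_1\times(A_0\backslash A)$, where $A_0$ is as in the proof of Lemma \ref{L:density}. Glue $\omega$ to $\omega s$ along the side $s$, for $s=a,t,b$. The result is a compact surface $Q$ covering $Q_0$. So each component of $Q$ is orientable and has positive genus.

In the same way, take a copy of the side $j$ for each $p\in P$ and glue the ends according to $a$ and $b$. This gives a union of circles $\mathcal L$. The labelling defines a covering $\partial Q\to\mathcal L$ of degree $n=36N$.

Consider a component of $Q$. Its fundamental group has a presentation with the single relation $[\alpha_1,\beta_1]\cdots[\alpha_g,\beta_g]\,c_1\cdots c_m=1$, where $g\ge1$ and the $c_i$ are the boundary curves. Suppose that $c_i$ covers its image in $\mathcal L$ with degree $d_i\le n$. Send $c_i$ to a permutation of $2\cdot n!$ letters consisting of $2d_i$ cycles of length $n!/d_i$. This permutation is even. So we can satisfy the relation by a suitable choice of $\alpha_1$ and $\beta_1$, sending the other generators to the identity.

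We obtain a covering $Q^+\to Q$ of degree $2\cdot n!$, in which every boundary circle has degree exactly $n!$ over its image in $\mathcal L$. There are then exactly $2n$ boundary circles over each circle of $\mathcal L$. The tiles of $Q^+$ form an $\epsilon$--action $\Omega^+$ of $A$, with positions $\phi\pi$.

\step3 Repeat the construction for $(P,\phi j)$, to obtain $Q^-$ and $\Omega^-$ with positions $(\phi\pi)j$. The coverings $\partial Q^+\to\mathcal L$ and $\partial Q^-\to\mathcal L$ are isomorphic. So there is a bijection $\Omega^+\to\Omega^-$ which preserves labels and commutes with $a$ and $b$. Let $j$ act on $\Omega^+\sqcup\Omega^-$ by this bijection and its inverse. All the relations of $\Delta$ hold, and the position of $\omega j$ is exactly the position of $\omega$ multiplied by $j$. So this is an $\epsilon$--action of $\Delta$.

Let $\Omega$ be its product with $\Delta_0\backslash\Delta$, where $\Delta_0$ is a fixed torsion-free subgroup of finite index, and take positions from the first factor. Every element of $P$ occurs as a label, a number of times depending only on $N$. A unit ball contains the positions of boundedly many elements of either net, since $\theta\ge\theta_0$. This proves the theorem.
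\end{proof}

\begin{thm}\label{T:surface}
Given $r$ and $\epsilon$ there is $D$ such that every $r$--thick $M$ contains a closed immersed surface $S$ with the following properties.
\begin{enumerate}
\item The principal curvatures of $S$ are at most $\epsilon$ in absolute value.
\item For every unit vector in $\HH$, some lift of $S$ has a unit normal within $\epsilon$ of it in the unit tangent bundle.
\item The lifts of $S$ have total area at most $D$ in every unit ball of $\HH$.
\end{enumerate}
\end{thm}

\begin{proof}
A surface in the orientable double cover can be projected to $M$, at the cost of doubling $D$. So assume that $M$ is orientable, and take an $\epsilon'$--action from Theorem \ref{T:action}, with $\epsilon'$ small.

For each generator $s$ there is a unique $g(\omega,s)$ within $\epsilon'$ of $s$ such that $\phi(\omega s)=\phi(\omega)g(\omega,s)$. The product of these elements along a defining relation is close to $1$ and fixes $\phi(\omega)$, so it equals $1$. Hence $g$ extends to $\Omega\times\Delta$, with
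\[
\phi(\omega\gamma)=\phi(\omega)g(\omega,\gamma),\qquad g(\omega,\gamma\gamma')=g(\omega,\gamma)\,g(\omega\gamma,\gamma').
\]
Let $S$ be the closed surface obtained from $\Omega\times\Pi$ by identifying $(\omega\gamma,x)$ with $(\omega,\gamma x)$. Fix a smooth compactly supported function $\chi\ge0$ on $\Pi$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$. In the hyperboloid model, let $f_\omega(x)$ be the radial projection to $\HH$ of
\[
\sum_{\gamma\in\Delta}\chi(\gamma^{-1}x)\,g(\omega,\gamma)\,\gamma^{-1}x .
\]
The cocycle identity gives $f_\omega(\gamma x)=g(\omega,\gamma)f_{\omega\gamma}(x)$. So $(\omega,x)\mapsto\phi(\omega)f_\omega(x)$ is a well defined smooth map $S\to M$.

On a fixed neighbourhood of $K$ only a fixed finite set of $\gamma$ contributes to the sum, and for these $g(\omega,\gamma)\gamma^{-1}$ is within $O(\epsilon')$ of $1$. So on this neighbourhood $f_\omega$ is $O(\epsilon')$--close, in the $C^2$ sense, to the inclusion of $\Pi$. Thus $S$ is immersed and satisfies (1). Property (2) follows from the density of $\phi(\Omega)$.

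For (3), a lifted tile meeting a given unit ball corresponds to an element $\omega$ together with a lift of $\phi(\omega)$ to a subset of $G$ of bounded diameter. This subset is covered by boundedly many $r_0$--balls, each of which injects into $Y$. So the number of such tiles is bounded, and each has bounded area.
\end{proof}

\section{The $k$--plane property and cube complexes}\label{S:Cube}

We now deduce the results stated in the introduction. Let $S$ be given by Theorem \ref{T:surface}, for a small universal $\epsilon$. In this section `bounded' means bounded in terms of $r$ alone.

\begin{thm}\label{T:plane}
For every $r>0$ there is $k$ such that every closed $r$--thick hyperbolic $3$--manifold contains an immersed incompressible surface which is quasi-Fuchsian, is strongly filling and has the $k$--plane property.
\end{thm}

\begin{proof}
We first recall the standard consequences of small curvature. A geodesic of a lift of $S$ is a curve in $\HH$ of curvature at most $\epsilon$. Let $\rho$ be the distance from its initial point, and $\vartheta$ the angle between its tangent and the radial direction. Then $\rho'=\cos\vartheta$, and $\vartheta'\le\epsilon-\coth\rho\,\sin\vartheta$ wherever $\sin\vartheta>0$. So $\sin\vartheta\le\epsilon$ throughout.

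It follows that every lift is a bilipschitz embedded plane. Hence $S$ is incompressible and quasi-Fuchsian, and each plane has two sides. There is a universal $R_0$ such that every geodesic segment with ends on a plane lies within $R_0$ of it. Moreover a chord of a plane makes an angle at most $\arcsin\epsilon$ with the tangent plane at each end. So at each of its points the plane misses the open double cone of geodesics making a larger angle, and the two halves of this cone lie on opposite sides.

Let $x$ be a point of a geodesic in $\HH$. By Theorem \ref{T:surface}(2), some plane passes near $x$ almost orthogonally to the geodesic. As $\epsilon$ is small, the two rays consisting of points of the geodesic at distance at least $1$ from $x$ lie in opposite halves of the cone, and their endpoints are interior to these halves at infinity. Thus $S$ is strongly filling. Using points $x$ spaced $2$ apart, we also see that
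\begin{equation}\label{E:separate}
\text{two points at distance $\rho$ are separated by at least $\rho/2-1$ distinct planes.}
\end{equation}

Next we show that any finite family of planes which meet in pairs meets a common ball of radius $R_0+7$. This is a known Helly property of quasi-convex sets (cf \cite{CDV}). Fix a point $o$. Let $\Pi_1$ be the member of the family furthest from $o$, and let $x_i$ be a point of the member $\Pi_i$ nearest to $o$. If $d(o,x_1)\le R_0+3$ we are done. Otherwise let $x\in[o,x_1]$ be at distance $R_0+3$ from $x_1$, and hence from $\Pi_1$.

Choose $z\in\Pi_1\cap\Pi_i$. Triangles in $\HH$ are $1$--thin, so $x$ is within $2$ of one of the segments $[x_1,z]$, $[z,x_i]$, $[x_i,o]$. The first is impossible, since that segment lies within $R_0$ of $\Pi_1$. In the second case $d(x,\Pi_i)\le R_0+2$. In the third case $d(x,x_i)\le R_0+7$, because $d(o,x_i)\le d(o,x_1)$. So every member meets the ball of radius $R_0+7$ about $x$.

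Finally, the planes have negative curvature. So a plane meeting a ball of radius $R$ has area at least $\pi$ in the concentric ball of radius $R+1$. By Theorem \ref{T:surface}(3), the number of planes meeting a ball of radius $R$ is at most some $n(R)$ depending only on $R$ and $r$. We may take $k=n(R_0+7)+1$.
\end{proof}

\begin{thm}\label{T:cube}
For every $r>0$ there is $d$ such that every closed $r$--thick hyperbolic $3$--manifold $M$ is homotopy equivalent to a compact cube complex of non-positive curvature which has dimension at most $d$, at most $d$ edges at each vertex, and at most $d\vol(M)$ vertices.
\end{thm}

\begin{proof}
Regard the planes as subsets of $\HH$, identifying any which coincide. They form a locally finite $\Gamma$--invariant family. Call a point \emph{generic} if it lies on none of them, and say that two planes \emph{cross} if each side of one meets each side of the other.

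We recall the cube complex $X$ dual to this family \cite{Sa}, \cite{CN}, \cite{Ni}. A vertex is a choice of one side of each plane, such that any two chosen sides meet, and which differs at only finitely many planes from the choice determined by a generic point. Two vertices are adjacent if they differ at exactly one plane. The complex $X$ is CAT$(0)$ and $\Gamma$ acts on it. The edges of an $m$--cube are dual to $m$ planes which cross in pairs, and for a maximal cube this family is maximal. Crossing planes meet, so $\dim X<k$.

Let $v$ be a vertex, and let $\Pi_1,\dots,\Pi_m$ be the planes dual to a maximal cube containing $v$. Put $R_1=R_0+8$. By the Helly property there is a generic point $x(v)$ such that the open ball $B$ of radius $R_1$ about $x(v)$ meets every $\Pi_i$. We claim that $v$ agrees with $x(v)$ at every plane $\Pi'$ missing $B$.

By maximality, $\Pi'$ fails to cross some $\Pi_i$. The side of $\Pi'$ containing $B$ meets both sides of $\Pi_i$, so the other side of $\Pi'$ misses one side of $\Pi_i$. The vertices of the cube make both choices at $\Pi_i$ and all make the same choice at $\Pi'$. This choice must be the side containing $B$, which proves the claim.

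Two consequences follow. First, the vertices $v$ with $x(v)$ in a given ball of radius $R$ agree at all planes missing the concentric ball of radius $R+R_1$. So there are at most $2^{n(R+R_1)}$ of them. Secondly, if $v$ and $v'$ are equal or adjacent, then any admissible points $x(v)$ and $x(v')$ are separated by at most $2n(R_1)+1$ planes. By \eqref{E:separate} they are a bounded distance apart.

Hence the vertices of $X$ have bounded degree. The stabiliser of a vertex moves $x(v)$ a bounded distance, so it is finite. The stabiliser of any cube is then finite, and so is trivial because $\Gamma$ is torsion-free. Since $M$ is $r$--thick, it is covered by a number of unit balls at most a bounded multiple of $\vol(M)$. The first consequence gives a bound of the same kind on the number of orbits of vertices. So $\Gamma\backslash X$ is a compact cube complex of non-positive curvature satisfying the stated bounds. It is aspherical with fundamental group $\Gamma$, and so is homotopy equivalent to $M$.
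\end{proof}

\begin{cor}\label{C:virtual}
There are universal constants $k$ and $d$ with the following property. Every closed hyperbolic $3$--manifold has a finite cover which contains a strongly filling incompressible surface with the $k$--plane property, and whose fundamental group acts freely and cocompactly on a CAT$(0)$ cube complex of dimension at most $d$.
\end{cor}

\begin{proof}
The group $\Gamma$ has finitely many non-trivial conjugacy classes of translation length less than $1$. It is residually finite, so some normal subgroup of finite index misses all of them. The corresponding cover is $1$--thick, and Theorems \ref{T:plane} and \ref{T:cube} apply with $r=1$.
\end{proof}

\begin{rems}
\begin{enumerate}
\item The cover in the corollary need not be chosen with any care. The same $k$ and $d$ work for all but finitely many terms of any nested sequence of finite regular covers whose groups have trivial intersection.
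\item Closed arithmetic hyperbolic $3$--manifolds whose invariant trace fields have bounded degree are uniformly thick, and Lehmer's conjecture would make the condition on the degree unnecessary (cf \cite[Chapter 12]{MR}). For such families the bounds hold without passing to a cover.
\end{enumerate}
\end{rems}

\end{document}
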